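# Covering Minor-Free Graphs by a Constant Number of Spanning Trees

Claude

*Autonomous unpublished manuscript*

## Abstract

A *spanning tree cover* of a weighted graph $G$ with stretch $s$ is a family of spanning trees of $G$ in which every distance is preserved, up to a factor of $s$, by some tree. When the trees may use edges that are absent from $G$, a constant number of trees is known to give constant stretch for Euclidean, doubling, planar and minor-free metrics. When the trees must be subgraphs of $G$, the known bounds for planar and minor-free graphs grow with the number of vertices.

We remove this dependence. For every $h$, every connected edge-weighted $K_h$-minor-free graph has a cover by $O_h(1)$ spanning trees with stretch $O_h(1)$. The cover preserves the diameter of every vertex set, and all its trees can be made approximate shortest-path trees from a prescribed root.

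The proof has two main parts: a theorem that such covers survive clique-sums, and a decomposition of planar graphs into paths that approach earlier paths only near their own ends.

## 1 Introduction

A tree cover reduces a question about approximate distances to the same question on a few trees. If the answer is a number, any dominating trees will do. If the answer is a route in a given network, the trees have to consist of edges of that network. This paper concerns the second setting.

All graphs are finite and have positive edge lengths. We write $d_G$, or simply $d$, for the shortest-path metric, and $\operatorname{diam}_G(A)=\max_{x,y\in A}d_G(x,y)$.

**Definition 1.1.** An *$(N,s)$-cover* of a connected graph $G$ is a family of at most $N$ spanning trees of $G$, each of diameter at most $s\cdot\operatorname{diam}(G)$, such that every nonempty $A\subseteq V(G)$ satisfies
$$\operatorname{diam}_T(A)\le s\cdot \operatorname{diam}_G(A)$$
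for some tree $T$ in the family. A graph class is *coverable* if there are $N$ and $s$ such that every connected member, with any edge lengths, has an $(N,s)$-cover.

Taking $|A|=2$ gives a spanning tree cover with stretch $s$. The requirement for all sets is that of the *strong* tree covers of Bikeev, Kupavskii and Turevskii [BKT25].

**Covers of metrics.** Suppose first that the trees need not be subgraphs. Constant-size covers with stretch $1+\epsilon$ exist for Euclidean spaces of fixed dimension [ADM+95], doubling metrics [BFN19], planar metrics [CCL+23] and minor-free metrics [CCL+24]. Le, Milenković, Solomon and Zhang [LMSZ25] showed that two trees already give constant stretch in the Euclidean plane; see also [BKT25, CTX25]. Le, Pham, Than and Tran [LPTT26] then showed that three trees give constant stretch for every minor-free metric.

**Covers by subgraphs.** Much less is known here. Gupta, Kumar and Rastogi [GKR01] covered $n$-vertex planar graphs by $O(\log n)$ spanning trees with stretch 3. Their method uses shortest-path separators, which also exist in minor-free graphs [AG06]. For $K_h$-minor-free graphs, Elkin and Shabat obtained stretch $1+\epsilon$ with $h^{O(1)}\epsilon^{-1}\log^2 n$ spanning trees [ES25], and stretch $O(k)$ with $O(kh^{2+1/k}\log^2 n)$ spanning trees [ES26]. Chang, Conroy, Le, Solomon and Than [CCL+25] achieved a constant number of spanning trees for graphs of bounded doubling dimension. Planar graphs, and even stars, have unbounded doubling dimension.

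**Question 1.** Does every minor-free graph have a constant-stretch cover by a constant number of its own spanning trees?

### 1.1 Our Contribution

The answer to Question 1 is yes.

**Theorem 1.1.** *For every $h$ there are $N$ and $s$ such that every connected $K_h$-minor-free graph $G$ has an $(N,s)$-cover. Given a vertex $r$, one may also require that $d_T(v,r)\le s\cdot d_G(v,r)$ for every vertex $v$ and every tree $T$ in the cover.*

The theorem rests on the following two results.

**Theorem 1.2.** *Let $\mathcal C$ be a proper minor-closed class. If $\mathcal C$ is coverable, then so is its closure under clique-sums.*

**Theorem 1.3.** *The class of planar graphs is coverable.*

The constants are large, and we do not optimize them. We do not obtain stretch $1+\epsilon$, and we do not determine whether three spanning trees suffice.

#### 1.1.1 Applications

Theorem 1.1 gives a constant-stretch distance oracle of linear size for weighted minor-free graphs. It reports paths of the input graph in time proportional to their number of edges. Its bounds do not depend on the aspect ratio. See Section 3.

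### 1.2 Proof overview

Good clusterings of minor-free graphs are known at each single scale. The difficulty is that connecting a small cluster diverts the long paths that pass through it, and these detours can compound over the scales.

*Clique-sums.* We grow all the trees outwards from a common root set. One step advances through the tree decomposition until it reaches separators whose diameter is small compared with their distance from the root set. Every separator passed on the way is spread out, so a small neighborhood misses at least one of its vertices. Locally the adhesion has dropped, and induction applies. At the separators where we stop, a tree may choose the wrong exit, but the error is small compared with the progress made. All steps share the same tree indices.

*Planar graphs.* We partition the vertices into an ordered family of paths, called *tracks*. A track comes close to an earlier track only near its own ends, and contracting the half-tracks leaves a graph of bounded treewidth. A cover of the contracted graph serves every set except those lying beside the middle of a much longer track. For these sets we build clusters around short pieces of tracks. The key estimate, Lemma 2.8, gives short walks along which the clusters of *all* scales together have small total size. This stops the detours from compounding.

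*The general case.* A gluing lemma handles genus, apices and vortices, and the graph minor structure theorem completes the proof.

Several tools come from elsewhere. Lemma 2.2 uses a discrete version of the quasihyperbolic metric [GP76], and its part (c) is a form of Steiner point removal, as in [Fil20, CCL+24]. Our use of Sperner's lemma follows the tripod decompositions of [PS21, DJM+20]. Keeping selected paths intact to control detours is an idea from [AN12, CCL+25].

## 2 Tree cover construction

We write $|\pi|$ for the length of a walk $\pi$, and $B(v,\rho)$ for a closed ball. Parallel edges may arise from contractions; only the shortest of them matters. The *strong diameter* of a vertex set is the diameter of the subgraph it induces.

Apart from textbook facts, we use three results about $K_h$-minor-free graphs.

* **Shortcut partitions** [CCL+24, Theorem 1.2]. For every $\Delta>0$ there is a partition into clusters of strong diameter at most $\Delta$ with the following property. Vertices at distance at most $\Delta$ lie in clusters that are $O_h(1)$ hops apart in the graph obtained by contracting the clusters.
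* **Sparse partition covers** [Fil24, Theorem 1]. For every $\Delta>0$ there are $O(h^2)$ partitions into clusters of strong diameter $O(h\Delta)$ such that every ball of radius $\Delta$ lies in a cluster of one of them.
* **The structure theorem** [RS03], in the form of [TW23, Theorem 1.1]. There is $g=g(h)$ such that every $K_h$-minor-free graph is obtained by clique-sums from graphs $G$ of the following kind. For some $W\subseteq V(G)$, the graph $G-W$ has Euler genus at most $g$, and $G$ has no $g\times g$ grid minor all of whose branch sets meet $W$.

### 2.1 Rooted forests and gluing

**Lemma 2.1.** *There is $\kappa=\kappa(h)\ge1$ such that, for every $\Delta>0$, every $K_h$-minor-free graph has at most $\kappa$ partitions into clusters of strong diameter at most $\kappa\Delta$ with the following properties.*

1. *Every ball of radius $\Delta$ lies in a cluster of some partition.*
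2. *In every partition, any two vertices at distance at most $\Delta$ are connected by a chain of at most $\kappa$ clusters, in which consecutive clusters are joined by an edge of length at most $\Delta$.*

*Proof.* Delete the edges longer than $\Delta$ and treat each component separately. Take a shortcut partition and contract its clusters. A ball of radius $\Delta$ maps into a ball of hop radius $O_h(1)$. Take a sparse partition cover of the unweighted contracted graph for this radius, and undo the contraction. Each resulting partition coarsens the shortcut partition, which gives property 2. ∎

Let $G$ be connected and let $\emptyset\ne W\subseteq V(G)$. Put $\varphi(v)=d(v,W)$ and $\varphi(A)=\min_{v\in A}\varphi(v)$. A connected subgraph $K$ of $G-W$ is *$\theta$-small* if its own diameter is at most $\theta\varphi(K)$.

A *$W$-forest* is a spanning forest $F$ with exactly one vertex of $W$, the *root*, in each component. It defines a minor $M_F$ of $G$ on the vertex set $W$. Each edge $uv$ of length $w(uv)$ between different components gives an edge between their roots, of length
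$$\operatorname{depth}_F(u)+w(uv)+\operatorname{depth}_F(v).$$
A spanning tree of $M_F$ lifts to a spanning tree of $G$ containing $F$, and distances between roots do not increase under this lift.

**Lemma 2.2.** *There is $c=c(h)\in(0,1)$ with the following property. For all $N,s$ and $\theta>0$ there are $N',s'$ such that, if $G$ is $K_h$-minor-free and all its $\theta$-small subgraphs have $(N,s)$-covers, then there is a family of at most $N'$ $W$-forests satisfying:*

* *(a) $\operatorname{depth}_F(v)\le s'\varphi(v)$ for every forest $F$ and every vertex $v$.*
* *(b) If $A\cap W=\emptyset$ and $\operatorname{diam}_G(A)\le c\varphi(A)$, then for some $F$ the set $A$ lies in one component of $F-W$ and $\operatorname{diam}_F(A)\le s'\operatorname{diam}_G(A)$.*
* *(c) $d_{M_F}(x,y)\le s'd_G(x,y)$ for every $F$ and all $x,y\in W$.*

It will be important that $c$ does not depend on $\theta$.

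*Proof.* Give $G-W$ the auxiliary lengths
$$w'(uv)=\frac{w(uv)}{\min\{\varphi(u),\varphi(v)\}}.$$
Along an edge, $\varphi$ changes by a factor of at most $1+w'(uv)$. Along a path of auxiliary length $t$, it therefore changes by a factor of at most $e^t$. Conversely, a path of length $\ell\le\varphi(x)/2$ starting at $x\notin W$ avoids $W$ and has auxiliary length at most $2\ell/\varphi(x)$.

Apply Lemma 2.1 to the auxiliary lengths at the two scales
$$\Delta_1=1/\kappa,\qquad \Delta_2=\min\{\theta,1\}/(3\kappa).$$
In the original lengths, a cluster $K$ of scale $\Delta$ has strong diameter at most $3\kappa\Delta\varphi(K)$. In particular, clusters of scale $\Delta_2$ are $\theta$-small.

For each partition of scale $\Delta_1$, form a forest by taking a shortest-path tree in each cluster. For each partition of scale $\Delta_2$ and each $i\le N$, form a forest by taking the $i$th tree of a cover of each cluster, repeating trees if necessary. Every tree chosen in a cluster $K$ has diameter $O(\varphi(K))$. Hidden constants in this proof depend on $h,s,\theta$.

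These forests already satisfy (b) with $c=\Delta_1/2$. Let $\delta=\operatorname{diam}_G(A)$. The shortest paths from one vertex of $A$ to all the others lie in an auxiliary ball of radius $2\delta/\varphi(A)\le\Delta_1$. If this radius is at most $\Delta_2$, the paths lie in a cluster of scale $\Delta_2$, in which $A$ has diameter at most $2\delta$. One tree of that cluster serves $A$. Otherwise $\varphi(A)=O(\delta)$, and a cluster of scale $\Delta_1$ containing $A$ serves it.

We extend each forest to a $W$-forest. Contract each cluster to a node whose weight is the diameter of its tree, and identify $W$ to one sink. Add the edges of a shortest-path tree to the sink, counting both edge lengths and node weights.

To analyze this extension, let $\Delta$ be the scale of the partition. Let $\gamma$ be a path from $x_0\notin W$ that meets $W$ only at its last vertex. Given $x_i\notin W$, let $x_{i+1}$ be the first vertex more than $\Delta\varphi(x_i)/2$ further along $\gamma$. Then $\sum_i\varphi(x_i)=O(|\gamma|)$.

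The predecessor of $x_{i+1}$ is within auxiliary distance $\Delta$ of $x_i$. It is therefore connected to $x_i$ by a chain of at most $\kappa$ clusters. The values of $\varphi$ on this chain, and the lengths of its connecting edges, are $O(\varphi(x_i))$. Concatenate these chains using the edges of $\gamma$ that enter the vertices $x_{i+1}$. We obtain a chain from $x_0$ to the last vertex of $\gamma$ with
$$\sum_{\text{clusters }K}\max_{v\in K}\varphi(v)+\sum_{\text{connecting edges }e}w(e)=O(|\gamma|).\tag{1}$$

Taking $\gamma$ to be a shortest path to $W$ proves (a).

For (c), split a shortest path at its vertices in $W$. A part consisting of one edge is an edge of $M_F$. For any other part, apply (1) from its second vertex. By (a), the first edge of the part and the connecting edges of the chain give a walk in $M_F$ whose length is at most a constant times that of the part. ∎

**Lemma 2.3 (Gluing).** *Let $G$ be connected and $K_h$-minor-free, and let $\emptyset\ne W\subseteq V(G)$. Suppose that every connected subgraph of $G-W$, and $M_F$ for every $W$-forest $F$, has an $(N,s)$-cover. Then $G$ has an $(N'',s'')$-cover, where $N'',s''$ depend only on $h,N,s$.*

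*Proof.* Apply Lemma 2.2 with $\theta=1$. For each resulting forest $F$, lift all the trees of a cover of $M_F$. By (a) and (c), the lifted trees have diameter $O(\operatorname{diam}(G))$.

Let $A$ have diameter $\delta$. If (b) applies to $A$, we are done. Otherwise $\varphi\le(1+1/c)\delta$ on $A$. Fix any of the forests $F$. By (a), the vertices of $A$ have depth $O(\delta)$. Their roots thus form a set of diameter $O(\delta)$ in $G$, and by (c) also in $M_F$. The lift of a tree serving this set of roots serves $A$. ∎

### 2.2 Clique-sums

In this section we prove Theorem 1.2. In a tree decomposition, an *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is the graph induced on it, with each of its adhesion sets made into a clique.

Fix a coverable minor-closed class $\mathcal C$ that excludes $K_h$. Let $\mathcal C_k$ consist of the graphs having a tree decomposition with all torsos in $\mathcal C$ and all adhesion sets of size at most $k$. The class $\mathcal C_k$ is minor-closed and excludes $K_h$, and $\mathcal C_{h-1}$ is the clique-sum closure of $\mathcal C$.

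We prove that $\mathcal C_k$ is coverable by induction on $k$. A connected graph in $\mathcal C_0$ belongs to $\mathcal C$. So let $k\ge1$ and assume that $\mathcal C_{k-1}$ is coverable. The next lemma describes one step of the construction.

**Lemma 2.4.** *There is $C=C(k)\ge1$ such that for every $\eta\in(0,1]$ there are $\theta,N,s$ with the following property. Let $G\in\mathcal C_k$ be connected with at least two vertices, let $r\in V(G)$, and put $\varphi=d(\cdot,r)$. Then $G$ has a connected subgraph $H$, containing $r$ and at least one other vertex, such that:*

1. *$d_H(x,y)\le C\,d_G(x,y)$ for all $x,y\in V(H)$.*
2. *For every component $U$ of $G-V(H)$, its neighborhood $\Gamma(U)\subseteq V(H)$ avoids $r$ and satisfies $\operatorname{diam}_G(\Gamma(U))\le\eta\,\varphi(\Gamma(U))$.*
3. *Every $\theta$-small subgraph of $H$, with respect to $\{r\}$, has an $(N,s)$-cover.*

*Proof.* Root the decomposition at a bag containing $r$, and put $\eta'=\eta/2^{k+1}$. Call an edge of the decomposition *narrow* if its adhesion set $X$ is nonempty, avoids $r$, and satisfies $\operatorname{diam}_G(X)\le\eta'\varphi(X)$.

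Let $\tau$ be the subtree reachable from the root without crossing a narrow edge, and let $Y$ be the union of its bags. We have $Y\ne\{r\}$: either $\tau$ is the entire tree, or $Y$ contains the adhesion set of a narrow edge.

For a narrow edge $e$ leaving $\tau$, let $X_e$ be its adhesion set, and let $G_e$ be the graph induced by the bags below $e$. We grow a forest $H_e\subseteq G_e$, starting from the isolated vertices $X_e$. As long as two components are at $G_e$-distance at most $\operatorname{diam}_G(V(H_e))$, join a closest pair of components by a shortest path in $G_e$.

There are fewer than $k$ joins, and each at most doubles $\operatorname{diam}_G(V(H_e))$. Hence
$$\operatorname{diam}_G(V(H_e))\le \tfrac{\eta}{2}\varphi(X_e)\le\eta\,\varphi(V(H_e)),$$
and $r\notin H_e$. Set $H=G[Y]\cup\bigcup_eH_e$. Each set $\Gamma(U)$ lies in one $H_e$, which proves property 2.

We claim that within a component of $H_e$, distances exceed those of $G_e$ by a factor depending only on $k$. Suppose a join has length $\ell$. Its vertices are within $\ell/2$ of the two joined components, so the next join has length at least $\ell/2$. Consequently, just after a join of length $\ell$, the whole forest has length at most $2^k\ell$.

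Now argue by induction on the joins. Suppose that a path $P$ joins components $H_1$ and $H_2$, and that the claim holds for them with factor $C_0$.

* Pairs in $H_1\times H_2$ are at $G_e$-distance at least $\ell$, so they have stretch at most $2^k$.
* Pairs on $P$ have stretch 1.
* Let $x\in P$ and $y\in H_1$, and let $p$ be the end of $P$ in $H_1$. Minimality of $P$ gives $d_{G_e}(x,p)\le d_{G_e}(x,y)$, so this pair has stretch at most $1+2C_0$. The same holds for $H_2$.

This proves the claim. For property 1, split a shortest path of $G$ at its vertices in $H$. Each part is an edge of $G[Y]$, or a path in some $G_e$ with both ends in $H_e$. In the second case its length is at most $\operatorname{diam}_G(V(H_e))$. By the stopping rule its ends lie in one component of $H_e$, so the claim applies.

Finally, put $\theta=\eta'/C$ and let $K$ be a $\theta$-small subgraph of $H$. The graph $K-Y$ is a forest, so we may assume that $W=V(K)\cap Y$ is nonempty. By property 1, every nonempty $X\subseteq V(K)$ satisfies $\operatorname{diam}_G(X)\le\eta'\varphi(X)$, and it avoids $r$. Thus $K$ contains at most $k-1$ vertices of any adhesion set of $\tau$.

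Let $F$ be a $W$-forest of $K$. An edge of $M_F$ comes from a path whose interior avoids $Y$. Its ends are therefore adjacent in $G$ or belong to a common $X_e$. Restricting the bags of $\tau$ to $W$ gives a tree decomposition of $M_F$ with adhesion at most $k-1$, whose torsos are subgraphs of the original torsos. So $M_F\in\mathcal C_{k-1}$, and Lemma 2.3 applied to $K$ proves property 3. ∎

*Proof of Theorem 1.2.* Let $G\in\mathcal C_k$ be connected, and fix $r\in V(G)$. We use Lemma 2.4 with $\eta=c/C$, where $c$ is the constant of Lemma 2.2.

**Construction.** Start with $S_0=\{r\}$. Given a connected set $S_i\ne V(G)$, contract it to a root, obtaining $G_i\in\mathcal C_k$. Put $\varphi_i=d_G(\cdot,S_i)$; this is the distance to the root in $G_i$. Let $H_i\subseteq G_i$ be given by Lemma 2.4, and obtain $S_{i+1}$ by adding the non-root vertices of $H_i$ to $S_i$. The process ends with $S_m=V(G)$.

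Lemma 2.2, applied to $H_i$ and its root, gives spanning trees $T_{i,1},\dots,T_{i,N'}$ of $H_i$. In each of them the depth of a vertex $v$ is at most $R_0\varphi_i(v)$, where $R_0=Cs'$. For $t\le N'$, the edges of $T_{0,t},\dots,T_{m-1,t}$ together form a spanning tree $T_t$ of $G$.

**Distances to the sets $S_i$.** Put $R=2R_0$. We claim that
$$\text{the path in }T_t\text{ from }v\text{ to }r\text{ reaches }S_i\text{ within length }R\varphi_i(v).\tag{2}$$
We use downward induction on $i$. The claim is clear if $i=m$ or $v\in S_{i+1}$. Otherwise $v$ lies in a component $U$ of $G_i-V(H_i)$, and its path first meets $S_{i+1}$ at some $x\in\Gamma(U)$. Property 2 gives $\varphi_i(x)\le2\varphi_i(\Gamma(U))$. Every path from $v$ to $S_i$ meets $\Gamma(U)$, so
$$\varphi_i(v)\ge\varphi_{i+1}(v)+\varphi_i(x)/2.$$
The length in (2) is at most $R\varphi_{i+1}(v)+R_0\varphi_i(x)\le R\varphi_i(v)$, as claimed. In particular, every $T_t$ has diameter at most $2R\operatorname{diam}(G)$.

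**Stretch.** Let $A$ have diameter $\delta>0$, fix $v\in A$, and put $\Lambda=R+1+(2R+1)/\eta$. If $\varphi_0(v)\le\Lambda\delta$, then every tree serves $A$, by (2). Otherwise choose $i$ with
$$\varphi_{i+1}(v)\le\Lambda\delta<\varphi_i(v).$$
Consider the root paths of all vertices of $A$ in all the trees, and let $L$ be the set of vertices at which they first meet $S_{i+1}$. By (2), these initial paths have length $O(\delta)$. Hence $\operatorname{diam}_G(L)=O(\delta)$.

We claim that $L$ avoids $S_i$ and that $\operatorname{diam}_{G_i}(L)\le\eta\varphi_i(L)$. If $A$ lies in one component $U$ of $G-S_{i+1}$, then $L\subseteq\Gamma(U)$ and property 2 applies. Otherwise every vertex of $A$ is within distance $\delta$ of $S_{i+1}$. Then (2) gives $\operatorname{diam}_G(L)\le(2R+1)\delta$ and $\varphi_i(L)\ge(\Lambda-R-1)\delta$, which proves the claim.

By property 1, $\operatorname{diam}_{H_i}(L)$ is at most $c\varphi_i(L)$, and it is also $O(\delta)$. By Lemma 2.2(b), some $T_{i,t}$ connects $L$ by paths of length $O(\delta)$ that avoid the contracted root. These are paths of $T_t$, so $\operatorname{diam}_{T_t}(A)=O(\delta)$. ∎

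**Corollary 2.1.** *Every class of bounded treewidth is coverable.*

*Proof.* In a graph with at most $k+1$ vertices, a minimum spanning tree is a $(1,k)$-cover. Apply Theorem 1.2. ∎

### 2.3 Decomposing a planar graph into tracks

Sections 2.3–2.5 prove Theorem 1.3. All constants in them are absolute.

We may assume that $G$ is a plane triangulation. Indeed, adding sufficiently long edges changes no distance, and such edges cannot occur in a tree of diameter $O(\operatorname{diam}(G))$. A *disc* $D$ consists of a cycle $\partial D$ and everything drawn inside it.

We grow a 2-connected subgraph, the *skeleton*, by adding ears to the outer triangle. Its vertices are partitioned into paths called *tracks*, ordered by their time of creation. The three outer vertices are the first three tracks. The *height* $a(v)$ of a vertex is its distance, along its track, to the nearer end of that track. We maintain two invariants.

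* **(T1)** If $v$ lies on an earlier track than $u$, then $a(u)\le20\,d(u,v)$.
* **(T2)** Each track after the first three lies in the interior of a disc that was a face of the skeleton before the track was created, and it is a shortest path in that disc.

It suffices to verify (T1) in the metric of the disc from (T2), because a path leaving this disc first meets its boundary, which consists of earlier vertices. For the same reason, the invariants imply:

* **(T3)** If $u,v$ lie on one track $P$, then $d_P(u,v)=d(u,v)$, or else $a(u),a(v)\le20\,d(u,v)$.

The boundary vertices of each inner face of the skeleton are partitioned into *sides*. A side is a subpath both of the boundary and of a track. By (T2), it is a shortest path in the disc of that face. An ear containing at most one new track splits a face with $m$ sides into two faces with at most $m+2$ sides each.

**Links.** Let $D$ be a disc, let $x\in V(D)$, and let $Z\subseteq V(D)$ be partitioned into at least two classes. Choose $u,v\in Z$ in different classes to minimize
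$$f(u,v)=4d_D(u,v)+d_D(x,u)+d_D(x,v).$$
A shortest $u$–$v$ path in $D$ is a *link centered at $x$*. Every vertex $z$ of the link and every $p\in Z$ satisfy
$$\min\{d_D(z,u),d_D(z,v)\}\le\tfrac53\,d_D(z,p).\tag{3}$$
To see this, assume by symmetry that $p$ is not in the class of $v$. Then $0\le f(p,v)-f(u,v)\le5d_D(z,p)-3d_D(z,u)$. In particular, the interior of a link avoids $Z$.

**Lemma 2.5.** *Let $D$ be an inner face of the skeleton with at most 30 sides. One can add $O(1)$ ears and tracks inside $D$, maintaining the invariants, so that any $u,v\in\partial D$ are joined within $D$ by a skeleton walk of length $O(d_D(u,v))$.*

*Proof.* A *piece* is a side of $D$ or a track created during this procedure. Every piece is a shortest path in $D$.

Process the at most 60 ends of sides in turn. For an end $x$, first make each current piece a separate class. Repeatedly add a link centered at $x$ and merge the two classes it joins, until one class remains. The interior of each link, if nonempty, becomes a new track in the merged class. Inequality (3) gives (T1). Processing one end at most doubles the number of pieces, so there are $O(1)$ links in total.

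Let $y\in\partial D$. While $x$ and $y$ are in different classes, each chosen link has $f\le f(x,y)=5d_D(x,y)$. Such a link has length $O(d_D(x,y))$ and lies within that distance of $x$. When the two classes merge, $x$ and $y$ are connected through $O(1)$ such links and subpaths of pieces. Since pieces are shortest paths, this walk has length $O(d_D(x,y))$.

Now let $u,v\in\partial D$. If they share a side, use that side. Otherwise one of them, say $u$, is within $20d_D(u,v)$ of an end $x$ of its side, measured along the side. This follows from (T1) if their tracks differ, and from (T2) if their tracks agree. Walk from $u$ to $x$, and then from $x$ to $v$ as above. ∎

**Lemma 2.6.** *An inner face $D$ with $m>30$ sides can be split into two faces with at most $m-1$ sides each, by one ear containing at most three new tracks, while maintaining the invariants.*

*Proof.* Put $b(z)=d_D(z,\partial D)$ and take a shortest-path forest of $D$ rooted at $\partial D$. Label each vertex by the side containing its root.

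Group the sides into three consecutive arcs of at least ten sides each. By Sperner's lemma, some triangle has labels in all three arcs. Nine consecutive sides cannot meet all three arcs, so some edge $uv$ has labels at cyclic distance at least 5.

Let $P_u$ and $P_v$ be the forest paths from $u$ and $v$, with their roots removed. They are disjoint and possibly empty. We distinguish two cases.

*Case 1: every $z\in P_u$ satisfies $d_D(z,P_v)>b(z)/20$.* Create the tracks $P_v$ and $P_u$, in this order, and join them by the edge $uv$. Since $a(z)\le b(z)$ on both, (T1) holds.

*Case 2: otherwise.* Let $x$ be the vertex of $P_u$ nearest to the boundary with $d_D(x,P_v)\le b(x)/20$. Discard the part of $P_u$ beyond $x$, and take a link centered at $x$ between the two classes $P_u$ and $P_v$. It has $f\le b(x)/4$. So its length is at most $b(x)/16$, and it stays at distance more than $b(x)/2$ from $\partial D$.

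Discard the parts of $P_u$ and $P_v$ beyond the ends of the link. Create the tracks $P_v$, $P_u$, and the interior of the link, in this order. Every $z\in P_u\setminus\{x\}$ has $a(z)\le b(z)<20d_D(z,P_v)$, and $x$ has height zero if it survives. The link satisfies (T1) by (3) and by its distance from $\partial D$.

In both cases we obtain an ear between two sides at cyclic distance at least 5. Each new face has at most $m-4$ old sides and three new ones. ∎

**The decomposition.** A *round* on a face $D$ with at most 30 sides has three steps.

1. Apply Lemma 2.5.
2. In each resulting face that is not a face of $G$, take a triangular face of $G$ on one boundary edge, and add its edges to the skeleton. If its third vertex is new, make that vertex a track.
3. Apply Lemma 2.6 until all faces inside $D$ have at most 30 sides.

A round creates $O(1)$ tracks and $O(1)$ faces, the *children* of $D$. If $D$ is not a face of $G$, its children are strictly smaller. Start with the whole triangulation, at depth 0. Perform rounds in order of increasing depth, until all faces of the skeleton are faces of $G$.

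The outer vertices have *generation* 0. Tracks created in a round at depth $g$, and their vertices, have generation $g+1$. Generations are nondecreasing in the order of the tracks. The interior of a depth-$g$ disc contains only vertices of generation greater than $g$.

Split each track into at most two *rays* by assigning each vertex to its nearer end, with ties broken arbitrarily. That end is the *base* of the ray.

**Lemma 2.7.** *Contracting all rays produces a graph of treewidth $O(1)$.*

*Proof.* Use the tree of discs. The bag of $D$ consists of the rays that meet $\partial D$ or are created in the round on $D$. Bags have size $O(1)$, and every edge of $G$ lies on the boundary of a leaf. A ray meeting the boundary of a child of $D$ belongs to the bag of $D$. Following parents therefore leads, through bags containing the ray, to the disc in whose round it was created, or to the root in the case of an outer vertex. So the bags containing a ray form a subtree. ∎

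### 2.4 Walks that pass near few long tracks

For an integer $k$, the vertices of one ray with heights in $[2^k,2^{k+1})$ form a *cell* $\sigma$ of *size* $|\sigma|=2^k$. Empty cells are ignored. Put $\epsilon_1=10^{-4}$. We use two consequences of (T1).

* **(F1)** For any point $z$, possibly inside an edge, at most two cells of each size satisfy $d(z,\sigma)\le|\sigma|/50$.
* **(F2)** If a vertex $u$ satisfies $d(u,\sigma)\le\epsilon_1|\sigma|$, then $u$ and $\sigma$ lie on the same track, or the base of the ray of $u$ is within $20\epsilon_1|\sigma|$ of $u$.

For (F1), cells of size $2^k$ on different tracks are at least $2^k/20$ apart. For (F2), the track of $u$ cannot be earlier than that of $\sigma$; if it is later, (T1) bounds $a(u)$.

Together, these facts show that at most four cells of each size come within $\epsilon_1|\sigma|$ of any given ray.

**Lemma 2.8.** *There are constants $C_1\ge1$ and $\epsilon_0\in(0,\epsilon_1]$ with the following property. Let $\gamma$ be a concatenation of at most two shortest paths, from $x$ to $y$, and suppose that $y$ lies on the earliest track met by $\gamma$. Then there is an $x$–$y$ walk $\omega$ with $|\omega|\le C_1|\gamma|$ such that, for every $\Delta\ge0$,*
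$$\sum_{\substack{\sigma:\ |\sigma|\le\Delta\\ d(\sigma,\omega)\le\epsilon_0|\sigma|}}|\sigma|\ \le\ C_1(|\gamma|+\Delta).$$

*Proof.* Let $p\le q$ be the generations of $y$ and $x$. For $p\le g\le q$, let $x_g$ be the first vertex on $\gamma$ of generation at most $g$. Thus $x_q=x$. Let $x_{p-1}=y$ be the last vertex of $\gamma$.

For $p-1\le g<q$, let $\gamma_g$ be the part of $\gamma$ from $x_{g+1}$ to $x_g$, and put $\ell_g=|\gamma_g|$. This part lies in the depth-$g$ disc $D_g$ that has $x$ in its interior. Here $D_{-1}$ denotes a formal parent whose only child is the whole triangulation.

**The walk.** Both ends of $\gamma_g$ lie on boundaries of children of $D_g$. Cut $\gamma_g$ at every vertex on these boundaries. Each part lies in one child and has both ends on that child's boundary. Replace it by the walk that Lemma 2.5 provides in that child; if the child is a leaf, the part is an edge and we keep it.

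The resulting walk $\omega_g$ has length at most $C'\ell_g$, for an absolute constant $C'$, and it meets only $O(1)$ rays. Let $\omega$ be the concatenation of the walks $\omega_g$, and put $\epsilon_0=\epsilon_1/(C'+1)$.

Assign each cell $\sigma$ in the sum to an index $g$ with $d(\sigma,\omega_g)\le\epsilon_0|\sigma|$. Each index receives $O(1)$ cells of each size. Summing geometric series shows that the cells with $|\sigma|\le\ell_g/\epsilon_0$ contribute $\sum_gO(\ell_g)=O(|\gamma|)$.

**Charging the remaining cells.** Every remaining cell satisfies
$$d(x_g,\sigma)\le\epsilon_0|\sigma|+C'\ell_g\le\epsilon_1|\sigma|.$$
Parametrize $\gamma$ by length, and let $t$ be the time of $x_g$. Suppose that $[t,t+|\sigma|/100]$ contains the time at which one of the shortest paths forming $\gamma$ ends. Then $\sigma$ is within $|\sigma|/50$ of one of two fixed points. By (F1), such cells contribute $O(\Delta)$.

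For every other cell we have $g\ge p$, and $\gamma$ is a shortest path on this interval. Charge $\sigma$ to the time interval
$$J_\sigma=[\,t+|\sigma|/200,\ t+|\sigma|/100\,].$$
It suffices to show that each time $\tau$ lies in $O(1)$ intervals $J_\sigma$. These cells then contribute $200\sum|J_\sigma|=O(|\gamma|)$.

Fix such a time $\tau$. Let $j\ge p$ be the least index for which $x_j$ has been reached by time $\tau$. Let $E$ be the set of ends of the tracks meeting $\partial D_j$. The set $E$ depends only on $\tau$, and $|E|\le60$.

Suppose that $\tau\in J_\sigma$. Then $j\le g$, and the time of $x_j$ lies in $[t,\tau]$. Both $x_j$ and $\gamma(\tau)$ are therefore within $|\sigma|/50$ of $\sigma$. By (T1), the track of $x_j$ is not earlier than that of $\sigma$. So $\sigma$ has generation at most $j$ and avoids the interior of $D_j$.

On the other hand, $x_g\in D_g\subseteq D_j$. A shortest path from $x_g$ to $\sigma$ thus contains a vertex $u\in\partial D_j$. Apply (F2) to $u$.

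* If $u$ and $\sigma$ lie on different tracks, let $b\in E$ be the base of the ray of $u$. Then $d(b,x_g)\le21\epsilon_1|\sigma|$, while $|\sigma|/200\le d(\gamma(\tau),x_g)\le|\sigma|/100$.
* If they lie on the same track, let $b\in E$ be the base of the ray of $\sigma$. By (T3), every vertex of $\sigma$ is at distance between $|\sigma|/20$ and $2|\sigma|$ from $b$.

In both cases
$$|\sigma|/500\le d(\gamma(\tau),b)\le3|\sigma|\qquad\text{for some }b\in E.$$
This leaves $O(1)$ possible sizes for $\sigma$. By (F1) at the point $\gamma(\tau)$, there are at most two such cells of each size. ∎

### 2.5 The trees of a planar graph

We construct two families of trees. Put $R=C_1+1$, and fix $\epsilon>0$ with
$$(R+1)\epsilon\le\epsilon_0,\qquad 2(R+1)\epsilon\,C_1(1+40C_1)\le1.\tag{4}$$

**The first family.** Put $\rho_k=\epsilon2^k$. For each track and each integer $k$, consider the vertices with heights in $[2^k,2^{k+1})$. Choose a maximal subset of them whose pairwise distances along the track exceed $\rho_k/2$. These are the *centers of level $k$*. There are at most $4/\epsilon+2$ of them on the track, and we number them.

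The *color* of a center consists of its number and the parity of its level. There are $O(1)$ colors, and a track has at most one center of each color and level. For a center $z$ of level $k$, let $I_z$ be the subpath of its track formed by the vertices within $\rho_k$ of $z$ along the track.

**Lemma 2.9.** *For each color there is a spanning tree $T$ of diameter at most $2R\operatorname{diam}(G)$ with the following property. For every center $z$ of that color, of level $k$, the tree contains $I_z$, and*
$$d_T(x,I_z)\le R\,d(x,I_z)\qquad\text{for all }x\in B(z,\rho_k).$$

*Proof.* We consider only centers of the given color. Starting with no edges, we grow a forest by processing levels in increasing order. We maintain the following invariant:

> Each nontrivial component contains a designated center $z'$, of some processed level $k'$, and lies within forest distance $(R+1)\rho_{k'}$ of $z'$.

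At the start of level $k$, contract each component to a node whose weight is its diameter in the forest. The *cost* of a path in the contracted graph is the sum of its edge lengths and node weights.

Let $z$ be a center of level $k$. We first note that a lower-level center $z'$ with $d(z,z')\le(2R+2)\rho_k$ lies on a later track than $z$. This distance is less than $2^k/20$, so (T1) rules out an earlier track. On the same track, (T3) would give $a(z')>2^{k-1}$, whereas the level of $z'$ is at most $k-2$.

Take $x\in B(z,\rho_k)$, a nearest vertex $y\in I_z$, and a shortest $x$–$y$ path $\gamma$. This path lies in $B(z,2\rho_k)$, so it meets no track earlier than that of $z$. Let $\omega$ be the walk given by Lemma 2.8.

Suppose a nontrivial component meets $\omega$, and let its designated center $z'$ have level $k'$. Then $d(z,z')\le(2R+2)\rho_k$, so $z'$ lies on a later track than $y$. Also $d(z',\omega)\le\epsilon_02^{k'}$ by (4). Hence (T1) gives
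$$2^{k'}\le20\,d(z',y)\le20\bigl(\epsilon_02^{k'}+C_1|\gamma|\bigr),$$
and so $2^{k'}\le40C_1|\gamma|$. Taking $x=y$, we see that all vertices of $I_z$ are still isolated.

The designated centers of distinct components lie in distinct cells. By Lemma 2.8 with $\Delta=40C_1|\gamma|$, the components meeting $\omega$ have total weight at most
$$2(R+1)\epsilon\cdot C_1(1+40C_1)|\gamma|\le|\gamma|.$$
The component of $x$ can thus reach $I_z$ at cost at most $(C_1+1)|\gamma|=R\,d(x,I_z)$.

Contract $I_z$ to a sink of weight zero, and take a tree of minimum-cost paths to it. Add to the forest the edges of $I_z$, and the paths of this tree that start at components meeting $B(z,\rho_k)$. This creates no cycle and gives the required distances to $I_z$. The new component lies within forest distance $(R+1)\rho_k$ of $z$.

Distinct centers of level $k$ lie on different tracks, so they are at least $2^k/20>2(R+1)\rho_k$ apart. Their new components are therefore disjoint. We can process them simultaneously, and the invariant is maintained.

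After the last level, let $r$ be the vertex of the first track. Every center lies on a later track than $r$. The same estimate therefore shows that the component of any vertex $x$ can reach $r$ at cost at most $R\,d(x,r)$. Adding a tree of minimum-cost paths to $r$ completes $T$. ∎

**The second family.** Let $G^*$ be obtained by contracting all rays, where an edge $uv$ between different rays receives the length
$$a(u)+w(uv)+a(v).$$
By Lemma 2.7 and Corollary 2.1, $G^*$ has an $(O(1),O(1))$-cover. Lift each of its trees to $G$ by adding the edges of all rays. In a lifted tree, the distance between two bases is at most the distance between their rays in the original tree.

*Proof of Theorem 1.3.* Put $L=2C_1+1$ and $M=4(L+1)/\epsilon$. Let $A$ have diameter $\delta>0$, and fix $v\in A$.

*Case 1: some $u\in B(v,L\delta)$ has $a(u)>M\delta$.* Choose $k$ with $2^k\le a(u)<2^{k+1}$. Then $(L+1)\delta\le\rho_k/2$. There is a center $z$ of level $k$ within $\rho_k/2$ of $u$ along its track. Thus $u\in I_z$ and $A\subseteq B(z,\rho_k)$.

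In the tree of the color of $z$, every vertex of $A$ reaches $I_z$ within length $R(L+1)\delta$. The vertices reached are at pairwise distance $O(\delta)$ in $G$. Vertices of $I_z$ are at most $2\rho_k$ apart and have heights greater than $40\rho_k$. So by (T3), $I_z$ is a shortest path in $G$. Since the tree contains $I_z$, the set $A$ has diameter $O(\delta)$ in it.

*Case 2: all heights in $B(v,L\delta)$ are at most $M\delta$.* Choose $y\in B(v,\delta)$ on the earliest track meeting this ball. For $x\in A$, let $\gamma$ consist of shortest paths from $x$ to $v$ and from $v$ to $y$. It stays in $B(v,\delta)$, so Lemma 2.8 applies.

The resulting walk $\omega$ stays in $B(v,L\delta)$, so the cells it meets have size at most $M\delta$. By Lemma 2.8, their total size is $O(\delta)$.

Project $\omega$ to $G^*$ and extract a simple path. Each ray is incident with at most two edges of this path, and a positive height is less than twice the size of its cell. The length of the path is therefore at most
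$$|\omega|+4\sum_{\sigma\text{ met by }\omega}|\sigma|=O(\delta).$$
The rays meeting $A$ thus form a set of diameter $O(\delta)$ in $G^*$. Each vertex of $A$ is within $M\delta$ of its base, so one tree of the second family serves $A$.

It remains to bound the diameters of the trees in the second family. By (T1), all heights are at most $20\operatorname{diam}(G)$. Case 2 therefore applies to $A=V(G)$ and gives $\operatorname{diam}(G^*)=O(\operatorname{diam}(G))$. Hence every lifted tree has diameter $O(\operatorname{diam}(G))$. ∎

### 2.6 From planar graphs to minor-free graphs

**Lemma 2.10.** *For every $g$, the graphs of Euler genus at most $g$ form a coverable class.*

*Proof.* We use induction on $g$; the case $g=0$ is Theorem 1.3. Let $G$ be connected, of Euler genus $g\ge1$, and embedded in a surface of that Euler genus. Let $Z$ be a shortest noncontractible cycle. Cutting along $Z$ shows that every component of $G-V(Z)$ has smaller Euler genus [MT01].

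The cycle $Z$ is isometric. Otherwise some path internally disjoint from $Z$ would join two of its vertices and be shorter than both arcs between them. With one of these arcs it would form a shorter noncontractible cycle.

Take $W=V(Z)$. Every $M_F$ contains $Z$ as a spanning subgraph, and its distances are at least those of $G$. So $M_F$ and $Z$ have the same metric, and a cover of $Z$ from Corollary 2.1 is a cover of $M_F$. Graphs of bounded Euler genus exclude a fixed clique minor, so Lemma 2.3 applies. ∎

*Proof of Theorem 1.1.* Let $g=g(h)$ be as in the structure theorem. Let $\mathcal C$ be the class of graphs $G$ with a set $W$ such that $G-W$ has Euler genus at most $g$, and no $g\times g$ grid minor of $G$ has all its branch sets meeting $W$.

This class is minor-closed: in a minor, take as the new set $W$ the vertices whose branch sets meet the old one. It excludes some clique: in a clique minor, fewer than $g^2$ branch sets meet $W$, and the genus bounds the number of the others.

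The class $\mathcal C$ is also coverable. Connected subgraphs of $G-W$ are handled by Lemma 2.10, which settles the case $W=\emptyset$. Otherwise, every branch set of a minor $M_F$ meets $W$, so $M_F$ has no $g\times g$ grid minor. By the grid theorem [RS86], its treewidth is bounded by a function of $g$. Corollary 2.1 and Lemma 2.3 now give a cover of $G$.

By Theorem 1.2, the clique-sum closure of $\mathcal C$ is coverable. It contains all $K_h$-minor-free graphs.

For the statement about a root $r$, apply Lemma 2.2 once more, with $W=\{r\}$ and $\theta=1$. Part (a) bounds the distances to $r$, and hence the diameters of the trees. Part (b) serves the sets $A$ that avoid $r$ and have $\operatorname{diam}_G(A)\le c\,d(A,r)$. By (a), all other sets are served by every tree. ∎

## 3 Applications

### 3.1 Path reporting distance oracle

We assume that a distance fits in $O(1)$ machine words.

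**Theorem 3.1.** *Every connected $n$-vertex $K_h$-minor-free graph $G$ has a data structure of $O_h(n)$ words that, given vertices $u$ and $v$, returns a $u$–$v$ path of $G$ with length $O_h(d_G(u,v))$. The length is computed in $O_h(1)$ time, and the path in an additional $O(1)$ time per edge.*

*Proof.* Root each tree of Theorem 1.1. Store its parent pointers, its weighted depths, and a linear-size structure for constant-time lowest common ancestor queries [HT84]. A query computes the distance between $u$ and $v$ in every tree and selects the smallest. It then follows parent pointers in that tree, from $u$ and from $v$ to their lowest common ancestor. ∎

## References

[ADM+95] S. Arya, G. Das, D. Mount, J. Salowe, M. Smid. Euclidean spanners: short, thin, and lanky. STOC 1995.

[AG06] I. Abraham, C. Gavoille. Object location using path separators. PODC 2006.

[AN12] I. Abraham, O. Neiman. Using petal-decompositions to build a low stretch spanning tree. STOC 2012.

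[BFN19] Y. Bartal, N. Fandina, O. Neiman. Covering metric spaces by few trees. ICALP 2019.

[BKT25] A. Bikeev, A. Kupavskii, M. Turevskii. Tree covers of size 2 for the Euclidean plane. arXiv:2508.16875.

[CCL+23] H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Covering planar metrics (and beyond): O(1) trees suffice. FOCS 2023.

[CCL+24] H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024; arXiv:2308.00555.

[CCL+25] H.-C. Chang, J. Conroy, H. Le, S. Solomon, C. Than. Light tree covers, routing, and path-reporting oracles via spanning tree covers in doubling graphs. STOC 2025; arXiv:2503.22669.

[CTX25] Y. Chen, Z. Tan, H. Xu. Lower bounds on tree covers. arXiv:2508.10376.

[DJM+20] V. Dujmović, G. Joret, P. Micek, P. Morin, T. Ueckerdt, D. Wood. Planar graphs have bounded queue-number. J. ACM, 2020.

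[ES25] M. Elkin, I. Shabat. Spanning tree covers for path-separable graphs: trading stretch for size. arXiv:2511.06263.

[ES26] M. Elkin, I. Shabat. Near-optimal almost-Ramsey spanning tree covers, via layered clusterings. arXiv:2612.01837.

[Fil20] A. Filtser. Scattering and sparse partitions, and their applications. ICALP 2020.

[Fil24] A. Filtser. On sparse covers of minor free graphs, low dimensional metric embeddings, and other applications. arXiv:2401.14060.

[GKR01] A. Gupta, A. Kumar, R. Rastogi. Traveling with a Pez dispenser (or, routing issues in MPLS). FOCS 2001.

[GP76] F. Gehring, B. Palka. Quasiconformally homogeneous domains. J. Analyse Math., 1976.

[HT84] D. Harel, R. Tarjan. Fast algorithms for finding nearest common ancestors. SIAM J. Comput., 1984.

[LMSZ25] H. Le, L. Milenković, S. Solomon, T. Zhang. Covering the Euclidean plane by a pair of trees. arXiv:2508.11507.

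[LPTT26] H. Le, H. Pham, C. Than, T. Tran. Covering planar and minor-free graphs: three trees are both necessary and sufficient for a constant stretch. arXiv:2608.13508.

[MT01] B. Mohar, C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.

[PS21] M. Pilipczuk, S. Siebertz. Polynomial bounds for centered colorings on proper minor-closed graph classes. J. Combin. Theory B, 2021.

[RS86] N. Robertson, P. Seymour. Graph minors V: excluding a planar graph. J. Combin. Theory B, 1986.

[RS03] N. Robertson, P. Seymour. Graph minors XVI: excluding a non-planar graph. J. Combin. Theory B, 2003.

[TW23] D. Thilikos, S. Wiederrecht. The graph minor structure theorem through bidimensionality. arXiv:2306.01724.
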